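\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ms}{\mathsf}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Joining Rigidity for Compact Character Varieties}
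\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nous classifions les couplages des actions du groupe modulaire d'une surface ferm\'ee de genre au moins 3 sur ses vari\'et\'es de caract\`eres \`a valeurs dans les groupes de Lie compacts, simples et simplement connexes. Nous en d\'eduisons que les isomorphismes et les facteurs mesurables de ces actions sont alg\'ebriques.
\vskip 0.2 truecm
\centerline{---------------------}
We classify the joinings of the actions of the mapping class group of a closed surface of genus at least 3 on its character varieties in compact, simple, simply connected Lie groups. We deduce that the measurable isomorphisms and factors of these actions are algebraic, and that the orbit equivalence class of the action determines the Lie group. The main tool is a rigidity theorem for pairs of representations whose eigenvalues satisfy a multiplicative relation along simple closed curves.
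\end{abstract}

\maketitle

\section{Introduction}

The horocycle flow of a hyperbolic surface of finite area has no measurable structure beyond the evident one. More precisely, Ratner proved that its isomorphisms \cite{ratner-rigidity}, its factors \cite{ratner-factors} and its joinings \cite{ratner-joinings} are all of algebraic origin. In particular, two such flows are either disjoint or come from commensurable surfaces.

We prove the corresponding three theorems for the action of the mapping class group on the character variety of a compact Lie group. Goldman \cite{goldman-ergodic} and Pickrell and Xia \cite{pickrell-xia} showed that the product of the symplectic volumes is an ergodic joining of any finite family of these actions. This leaves open the problem of finding the other joinings, and we solve it in every genus greater than 2. To our knowledge, the answer was not known even for two copies of the $\ms{SU}(2)$ character variety.

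\subsection*{Character varieties}
Let $S$ be a closed oriented surface of genus $g\ge 3$, with fundamental group $\pi$ and mapping class group $\Mod(S)$. By a {\em simple group} we mean a compact connected Lie group $K$ whose Lie algebra $\fk$ is simple. Its {\em character variety} is
$$X(K)=\Hom(\pi,K)/K.$$
A {\em moduli space} is a connected component $X$ of some $X(K)$, equipped with its symplectic volume $\mu$, normalized to have mass one. The group $\Mod(S)$ preserves $X$ and $\mu$. If $K$ is simply connected, then $X(K)$ is connected.

A subgroup $\Gamma$ of $\Mod(S)$ is {\em twist-rich} if it contains a non-zero power of the Dehn twist about each non-separating simple closed curve. For instance, $\Mod(S)$ and its finite index subgroups are twist-rich. A {\em $\Gamma$-joining} of moduli spaces $(X_1,\mu_1),\ldots,(X_k,\mu_k)$ is a probability measure on $X_1\times\cdots\times X_k$ which has marginals $\mu_1,\ldots,\mu_k$ and is invariant under the diagonal action of $\Gamma$.

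\subsection*{Joining rigidity}
Suppose that $K$ and $K'$ are simply connected simple groups. A {\em standard isomorphism} from $X(K)$ to $X(K')$ is a map
$$[\rho]\mapsto[\chi\cdot(\theta\circ\rho)],$$
where $\theta:K\to K'$ is an isomorphism and $\chi$ is a homomorphism from $\pi$ to the center of $K'$. There are finitely many such maps. They preserve the volume and commute with a finite index subgroup of $\Mod(S)$.

To construct a joining of $X(K_1),\ldots,X(K_k)$, divide the indices into blocks. Choose one coordinate in each block at random, independently for different blocks, and obtain the other coordinates of the block from it by fixed standard isomorphisms. We call the finitely many measures which arise in this way {\em algebraic joinings}. The product measure is the one whose blocks are singletons.

\begin{theorem}{\sc[Joining Rigidity]}
\label{joinings}
Let $K_1,\ldots,K_k$ be simply connected simple groups and let $\Gamma$ be twist-rich. Every $\Gamma$-joining of $X(K_1),\ldots,X(K_k)$ is a convex combination of algebraic joinings.
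\end{theorem}

The hypothesis on the genus cannot be dropped: in genus 2 the hyperelliptic involution produces further joinings, see Section \ref{sec:joinings}.

Theorem \ref{joinings} is a consequence of a statement which holds for all moduli spaces. We say that $\rho_1:\pi\to K_1$ and $\rho_2:\pi\to K_2$ are {\em isogenous} if some isomorphism of Lie algebras from $\fk_1$ to $\fk_2$ intertwines $\Ad\rho_1$ and $\Ad\rho_2$.

\begin{theorem}{\sc[Independence]}
\label{independence}
Let $\Gamma$ be twist-rich and let $\nu$ be a $\Gamma$-joining of moduli spaces $X_1,\ldots,X_k$. If, for $\nu$-almost every point, no two coordinates are isogenous, then $\nu=\mu_1\times\cdots\times\mu_k$.
\end{theorem}

In particular, moduli spaces of groups with different Lie algebras are disjoint, and pairwise independent joinings are independent.

Joinings are invariant measures on the character variety of $K_1\times\cdots\times K_k$. So these theorems belong to the general problem of describing invariant measures and orbit closures in compact character varieties, see Goldman \cite[Section 2]{goldman-survey} and Filip \cite{filip}. Previte and Xia \cite{previte-xia} proved that representations with dense image in $\ms{SU}(2)$ have dense orbits. Cantat, Dupont and Martin-Baillon classified stationary measures on Markov surfaces \cite{CDM-markov}, and Bouilly and Maret \cite{bouilly-maret} studied invariant measures on Deroin--Tholozan components. Closest to our results, Cantat, Dupont and Martin-Baillon \cite{CDM-free} described the orbit closures and invariant measures of $\Aut(F_n)$ on $\Hom(F_n,G)$, for compact $G$, when $n$ is large compared with $G$.

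In our theorems the genus does not depend on the groups. In this range one cannot expect every invariant measure to come from a closed subgroup, since there are representations with infinite image whose conjugacy classes are fixed by $\Mod(S)$, see Biswas, Koberda, Mj and Santharoubane \cite{BKMS}. We do not classify invariant measures with arbitrary marginals.

\subsection*{Isomorphisms and factors}
In the next three statements $K$ and $K'$ are simply connected simple groups and $\Gamma$ is twist-rich. The standard isomorphisms from $X(K)$ to itself form a finite group $W(K)$, isomorphic to $H^1(S;Z(K))\rtimes\Out(K)$.

\begin{theorem}{\sc[Isomorphism Rigidity]}
\label{isomorphisms}
Every $\Gamma$-equivariant measure preserving map from $X(K)$ to $X(K')$ agrees almost everywhere with a standard isomorphism. The centralizer of $\Mod(S)$ in the group of measure preserving transformations of $X(K)$ is $\Out(K)$.
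\end{theorem}

\begin{theorem}{\sc[Factor Rigidity]}
\label{factors}
Every non-trivial measurable factor of the action of $\Gamma$ on $X(K)$ is the quotient of $X(K)$ by a subgroup of $W(K)$ normalized by $\Gamma$.
\end{theorem}

Thus the action has no proper non-trivial factor when $K$ is $\ms G_2$, $\ms F_4$ or $\ms E_8$. The action of $\Mod(S)$ on $X(\ms{SU}(2))$ has exactly one, namely the component of the trivial representation in $X(\ms{SO}(3))$.

Combining Theorem \ref{isomorphisms} with work of Kida \cite{kida}, we obtain

\begin{theorem}{\sc[Orbit Equivalence]}
\label{orbit}
If the actions of $\Mod(S)$ on $X(K)$ and $X(K')$ are stably orbit equivalent, then $K$ is isomorphic to $K'$.
\end{theorem}

In Section \ref{sec:factors} we also show that an ergodic joining of $X(K)$ with an arbitrary action is either the product or a finite extension of that action.

\subsection*{Relations along simple curves}
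Let $x$ be a regular element of a product $G$ of simple groups, and let $\ft(x)$ be the Cartan subalgebra which it centralizes. We write
$$\ft(x)=\fa(x)\oplus\fn(x),$$
where $\fa(x)$ is the Lie algebra of the closure of the group generated by $x$, and $\fn(x)$ is its orthogonal complement for the Killing form. The space $\fn(x)$ records the multiplicative relations between the eigenvalues of $x$.

A pair of elements of $\pi$ is a {\em crossing pair} if it is represented by two simple loops which meet only at the basepoint, and cross there. We call the members of crossing pairs {\em non-separating}. A representation $\rho:\pi\to G$ is {\em balanced} if it sends non-separating elements to regular elements and
$$\fa(\rho(a))\perp\fn(\rho(b))$$
for every crossing pair $(a,b)$. We will see that almost every point of a joining is balanced. The heart of the paper is the following pointwise result. It concerns {\em generic} representations, which form a subset of full measure in each moduli space and are defined in Section \ref{sec:transverse}.

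\begin{theorem}{\sc[Rigidity for Pairs]}
\label{pairs}
Let $\rho_1:\pi\to K_1$ and $\rho_2:\pi\to K_2$ be generic representations into simple groups, and suppose that $\rho=(\rho_1,\rho_2)$ is balanced. Then either $\fn(\rho(a))=0$ for every non-separating $a$, or $\rho_1$ and $\rho_2$ are isogenous.
\end{theorem}

\subsection*{Structure of the proof}
A measure invariant under a Dehn twist about $a$ is invariant under the twist flows in the directions of $\fa(\rho(a))$. A relation between the eigenvalues of $\rho(b)$ which holds on a set of positive measure must persist along these flows. In Section \ref{sec:relations} we differentiate it and find that $\rho$ is balanced. If there are no relations, one can twist each coordinate separately, and the joining is the product.

If there is a relation, we use two families $U$ and $V$ of loops, constructed in Section \ref{sec:transverse}, such that every loop in $U$ crosses every loop in $V$. The spaces $\fa(\rho(u))$ and $\fn(\rho(v))$ then span two orthogonal subspaces of $\fk_1\oplus\fk_2$. By a transversality statement, these subspaces are complementary, so each determines the other. Each of the Humphries generators fixes $U$ or $V$, and it follows in Section \ref{sec:pairs} that both subspaces are invariant under $\Ad\rho$. The first is the graph of the required isomorphism.

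Several of our techniques have appeared before. The passage from Dehn twists to twist flows is due to Goldman \cite{goldman-ergodic}, see also Goldman--Xia \cite{goldman-xia}, and Proposition \ref{balanced} is a measure theoretic form of Goldman's product formula \cite{goldman-invariant}. Bridgeman, Canary and Labourie \cite{BCL} used twist families to control the relative positions of the eigenlines of simple curves, and transversality to assemble this information into a conjugacy between Hitchin representations. We use this technique with Cartan subalgebras in place of eigenlines. The deduction of Theorems \ref{isomorphisms} and \ref{factors} from the classification of joinings follows a standard pattern, see Ratner \cite{ratner-joinings} and del Junco--Rudolph \cite{delJunco-rudolph}.

\section{Character varieties and twist flows}
\label{sec:background}

\subsection{Definitions}
Fix a basepoint $*$ in $S$. The group $\Aut(\pi)$ is identified with the group of isotopy classes of homeomorphisms of $(S,*)$. Its orientation preserving subgroup $\Aut^+(\pi)$ contains the inner automorphisms, and the quotient is $\Mod(S)$, see \cite[Chapter 8]{FM}.

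A {\em standard system} is the image, under an element of $\Aut(\pi)$, of the generators $(a_1,b_1,\ldots,a_g,b_g)$ of the usual presentation
$$\pi=\Big\langle a_1,b_1,\ldots,a_g,b_g\ \Big|\ \prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}=1\Big\rangle.$$
By the classification of surfaces, the crossing pairs are exactly the pairs $(a_1,b_1)$ which begin a standard system. If $(a,b)$ is a crossing pair, so is $(b,a)$.

In what follows, $K$ is a simple group and $G$ is a finite product of simple groups. We give their Lie algebras the inner product $\langle\cdot,\cdot\rangle$ opposite to the Killing form. A probability measure $\nu$ on $\Hom(\pi,G)/G$ has a unique conjugation invariant lift $\tilde\nu$ to $\Hom(\pi,G)$. If $\nu$ is invariant under the mapping class of $\phi\in\Aut^+(\pi)$, then, by uniqueness, $\tilde\nu$ is invariant under $\rho\mapsto\rho\circ\phi$.

\subsection{The symplectic volume}
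We recall some classical facts, see Goldman \cite{goldman-symplectic,goldman-survey} and Ramanathan \cite{ramanathan}. Given a standard system, lift the elements $\rho(a_i)$ and $\rho(b_i)$ to the universal cover $\widetilde K$ of $K$. The product of their commutators lies in the kernel of $\widetilde K\to K$, and the components of $\Hom(\pi,K)$ are the level sets of this invariant. In each component, the representations with finite centralizer form a connected real analytic manifold. The lift $\tilde\mu$ of the symplectic volume is in the Lebesgue class of this manifold.

\begin{theorem}{\rm (Pickrell--Xia \cite[Thm. 0.1]{pickrell-xia})}
\label{ergodic}
The group $\Mod(S)$ acts ergodically on every moduli space $(X,\mu)$.
\end{theorem}

We will often use the following lemma to reduce questions about $\mu$ to questions about Haar measure.

\begin{lemma}
\label{handles}
For any moduli space and any standard system, the law of
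$$\big(\rho(a_1),\rho(b_1),\ldots,\rho(a_{g-1}),\rho(b_{g-1})\big)$$
under $\tilde\mu$ is absolutely continuous with respect to Haar measure on $K^{2g-2}$.
\end{lemma}

\begin{proof}
Let $O$ be the set of $\rho$ in the given component such that $(\rho(a_g),\rho(b_g))$ has finite centralizer. Every element of $\widetilde K$ is a commutator, by Got\^o's theorem \cite{goto}. So we may prescribe the last pair arbitrarily and solve for the first, which shows that $O$ is non-empty. The complement of $O$ is defined by analytic equations, hence $O$ has full measure. The commutator map $K^2\to K$ is a submersion at any pair with finite centralizer \cite[Section 3.7]{goldman-symplectic}. Therefore the map in the statement is a submersion on $O$, and preimages of null sets are null.
\end{proof}

\subsection{Twist flows}
Let $(a,b)$ be a crossing pair and complete it to a standard system. Let $\tau$ be the automorphism which sends $b$ to $ba$ and fixes the other generators. Its mapping class is the Dehn twist about $a$, or the inverse twist. If $\rho\in\Hom(\pi,G)$ and $z$ commutes with $\rho(a)$, let $\rho^z$ be the representation which sends $b$ to $\rho(b)z$ and agrees with $\rho$ on the other generators. Then
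$$\rho\circ\tau^n=\rho^{z}\qquad\text{for}\qquad z=\rho(a)^n.$$
Let $A_m(\rho)$ be the closure of the group generated by $\rho(a)^m$, with its Haar probability measure $dz$.

\begin{lemma}
\label{averaging}
If a probability measure $\tilde\nu$ on $\Hom(\pi,G)$ is invariant under $\tau^m$, with $m\ne0$, then for every bounded Borel function $F$,
$$\int F\,d\tilde\nu=\int\left(\int_{A_m(\rho)}F(\rho^z)\,dz\right)d\tilde\nu(\rho).$$
\end{lemma}

\begin{proof}
The powers of $\rho(a)^m$ are equidistributed in $A_m(\rho)$. So, if $F$ is continuous, the averages $\frac1N\sum_{n=1}^NF(\rho\circ\tau^{mn})$ converge to the inner integral for every $\rho$, and the identity follows by bounded convergence. Both sides define Borel probability measures, so it extends to bounded Borel functions.
\end{proof}

\section{Transverse Cartan subalgebras}
\label{sec:transverse}

In this section we define generic representations and show that they have full measure. The main point is that the Cartan subalgebras attached to a certain family of simple loops span the Lie algebra.

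\subsection{Regular elements}
For $x\in G$, let $\ft(x)$ be the fixed space of $\Ad(x)$. Its dimension is at least the rank of $G$, and $x$ is {\em regular} when equality holds. A regular element lies in a unique maximal torus, whose Lie algebra is $\ft(x)$, and $\ft(x)$ varies continuously on the regular set. We say that $x$ is {\em generating} if its powers are dense in a maximal torus. Equivalently, $x$ is regular and $\fn(x)=0$. Almost every element of $G$ is generating.

If $x$ is regular, a vector of $\ft(x)$ is {\em rational} if it lies in the rational span of the kernel of the exponential map of $\ft(x)$. The space $\fa(x)$ is spanned by rational vectors, since it is the Lie algebra of a subtorus. On rational vectors, the Killing form takes values in a fixed real multiple of $\mathbb Q$. So $\fn(x)$ is also spanned by rational vectors.

\begin{lemma}
\label{angles}
Let $K$ be simple and let $D\subset\mathbb R$ be countable. For almost every $(x,y)\in K^2$, one has $\langle h,h'\rangle\notin D$ for all non-zero rational vectors $h\in\ft(x)$ and $h'\in\ft(y)$.
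\end{lemma}

\begin{proof}
Fix regular elements $x$ and $y$, and non-zero rational vectors $h\in\ft(x)$ and $h'\in\ft(y)$. The analytic function $k\mapsto\langle\Ad(k)h,h'\rangle$ on $K$ has mean zero. It does not vanish identically, because the adjoint representation is irreducible. So it is non-constant, and it takes values in $D$ only on a null set. There are countably many choices of $(h,h')$, so the conclusion holds for $(kxk^{-1},y)$ for almost every $k$. The lemma follows from Fubini's theorem and the conjugation invariance of Haar measure.
\end{proof}

\subsection{Two families of loops}
Realize $S$ as a double cover of the sphere, branched over $2g+2$ points of the equator. The preimages of the arcs between consecutive branch points are simple closed curves $c_1,\ldots,c_{2g+2}$. Two of them cross once if their indices are consecutive modulo $2g+2$, and are disjoint otherwise. Place the basepoint at $c_{2g+1}\cap c_{2g+2}$, and let $u_0$ and $v_0$ be the elements of $\pi$ obtained by orienting $c_{2g+1}$ and $c_{2g+2}$.

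For $1\le i\le 2g$, let $\tau_i\in\Aut^+(\pi)$ be the Dehn twist about $c_i$. Let $\tau_0$ be the twist about one boundary component of a thin neighborhood of $c_1\cup c_2\cup c_3$. A thin neighborhood of $c_1\cup\cdots\cup c_{2g}$ is the complement of a disk containing the basepoint, and our twists are its Humphries generators. Therefore $\tau_0,\ldots,\tau_{2g}$ generate $\Aut^+(\pi)$, see \cite[Cor. 4.16 and Thm. 5.3]{FM}.

Let $U$ be the orbit of $u_0$ under $\langle\tau_{2g-1},\tau_{2g}\rangle$, and let $V$ be the orbit of $v_0$ under $\langle\tau_1,\tau_2\rangle$. The next lemma uses that $g\ge3$.

\begin{lemma}
\label{families}
Every element of $U\times V$ is a crossing pair. Each of $\tau_0,\ldots,\tau_{2g}$ fixes $U$ pointwise or fixes $V$ pointwise.
\end{lemma}

\begin{proof}
The curves $c_1,c_2,c_3$ are disjoint from $c_{2g-1},c_{2g},c_{2g+1}$. So, if $0\le i\le3$, then $\tau_i$ commutes with $\tau_{2g-1}$ and $\tau_{2g}$ and fixes $u_0$. Hence it fixes $U$ pointwise. Likewise $c_4,\ldots,c_{2g}$ are disjoint from $c_{2g+2},c_1,c_2$, so $\tau_i$ fixes $V$ pointwise if $4\le i\le 2g$.

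Now let $\phi\in\langle\tau_{2g-1},\tau_{2g}\rangle$ and $\psi\in\langle\tau_1,\tau_2\rangle$. By the previous paragraph, $\phi\psi$ takes the crossing pair $(u_0,v_0)$ to $(\phi(u_0),\psi(v_0))$.
\end{proof}

\subsection{Spanning}
We first treat a problem about three free variables.

\begin{lemma}
\label{three variables}
Let $K$ be simple. For almost every $(x,y,z)\in K^3$,
$$\ft(zyx)+\sum_{m\in\mathbb Z}\ft(y^mx)=\fk.$$
\end{lemma}

\begin{proof}
We construct one such triple and then argue by analyticity. Let $T$ be a maximal torus, of dimension $r$ and with Lie algebra $\ft$, and let $x$ represent a Coxeter element $w$ of its Weyl group. Recall that $w$ fixes no non-zero vector of $\ft$ and has exactly $r$ orbits on the set of roots, see \cite[V.6.2 and VI.1.11]{bourbaki} or Kostant \cite{kostant}.

The map $\Ad(x)$ cyclically permutes the root lines in each orbit. So it fixes at most one line in their sum, and such a line has non-zero projection to each of these root lines. Since $\dim\ft(x)\ge r$, every orbit contributes a fixed line. Thus $x$ is regular, and the complexification of $\ft(x)$ has non-zero projection to every root line.

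The endomorphism $s\mapsto sxs^{-1}x^{-1}$ of $T$ is onto, since its differential $1-w$ is invertible. So $Tx$ is the orbit of $x$ under conjugation by $T$. Its elements are therefore regular, and $\sum_{t\in T}\ft(tx)$ is the smallest $T$-invariant subspace containing $\ft(x)$. The roots are distinct characters of $T$, so this subspace contains $\ft^\perp$. Let $y$ be a generating element of $T$. By continuity, the spaces $\ft(y^mx)$ span the same subspace. Choose $z$ so that $zyx=y$, which gives $\ft(zyx)=\ft$. We have found a triple, and finitely many of the words in the statement, whose values $x_1,\ldots,x_N$ at this triple are regular and satisfy $\sum_j\ft(x_j)=\fk$.

For $k\in K$, write $\det(s-\Ad(k))=(s-1)^rq_k(s)$ and let $P(k)=q_k(\Ad(k))$. Then $P(k)$ depends analytically on $k$, and equals $q_k(1)$ times the orthogonal projection onto $\ft(k)$. Moreover, $q_k(1)>0$ if $k$ is regular. So $\det\sum_jP(x_j)$, regarded as an analytic function on $K^3$, is non-zero at our triple, and hence almost everywhere. Wherever it is non-zero, the spaces $\ft(x_j)$ span $\fk$.
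\end{proof}

A representation $\rho:\pi\to K$ into a simple group is {\em generic} if it has the following properties.
\begin{enumerate}
\item[(G1)] For every non-separating $a$, the element $\rho(a)$ is generating.
\item[(G2)] For every crossing pair $(a,b)$, no non-zero rational vector of $\ft(\rho(a))$ is orthogonal to a non-zero rational vector of $\ft(\rho(b))$.
\item[(G3)] For every $\phi\in\Aut^+(\pi)$,
$$\sum_{u\in U}\ft\big(\rho(\phi(u))\big)=\fk=\sum_{v\in V}\ft\big(\rho(\phi(v))\big).$$
\end{enumerate}

\begin{proposition}
\label{generic}
For any moduli space, $\tilde\mu$-almost every representation is generic.
\end{proposition}

\begin{proof}
There are countably many conditions, so we may check them one at a time. Conditions (G1) and (G2) follow from Lemmas \ref{handles} and \ref{angles}. Since $\tilde\mu$ is invariant under $\Aut^+(\pi)$, it suffices to check (G3) when $\phi$ is the identity.

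Let $\alpha$ be the initial arc of $u_0$ which ends on $c_{2g}$, and let $p=\alpha\, c_{2g}\,\alpha^{-1}$. We orient $c_{2g}$ so that $\tau_{2g}(u_0)=pu_0$. Let $\beta$ be the arc of $c_{2g}$ which runs, in the positive direction, from the end of $\alpha$ to $c_{2g-1}$. Let $q=\alpha\beta\,c_{2g-1}\,\beta^{-1}\alpha^{-1}$, with $c_{2g-1}$ oriented so that $\tau_{2g-1}(p)=qp$. Since $\tau_{2g}$ fixes $p$ and $\tau_{2g-1}$ fixes $u_0$, the family $U$ contains $qpu_0$ and all the elements $p^mu_0$.

The triple $(u_0,p,q)$ is a free basis of the fundamental group of the graph $c_{2g-1}\cup c_{2g}\cup c_{2g+1}$. So it extends to a free basis of the fundamental group of $c_{2g-2}\cup\cdots\cup c_{2g+1}$. A regular neighborhood of the latter graph has genus two and one boundary component. Hence its fundamental group also has a free basis $(a_1,b_1,a_2,b_2)$ which begins a standard system. A change of free basis is a product of Nielsen moves, so it preserves Haar measure on $K^4$. Since $g\ge3$, Lemma \ref{handles} implies that $(\rho(u_0),\rho(p),\rho(q))$ has an absolutely continuous law. Lemma \ref{three variables} now gives the first equality in (G3).

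The second equality is proved in the same way, using $c_{2g+2},c_1,c_2,c_3$ in place of $c_{2g+1},c_{2g},c_{2g-1},c_{2g-2}$.
\end{proof}

\section{Relations along simple curves}
\label{sec:relations}

We show that invariance under Dehn twists forces almost every representation to be balanced. No assumption on the marginals is needed here.

\begin{proposition}
\label{balanced}
Let $\Gamma$ be twist-rich and let $\nu$ be a $\Gamma$-invariant probability measure on $\Hom(\pi,G)/G$. For $\tilde\nu$-almost every $\rho$, one has
$$\fa(\rho(a))\perp\fn(\rho(b))$$
for every crossing pair $(a,b)$ such that $\rho(b)$ is regular.
\end{proposition}

We begin with the corresponding statement along a single orbit of the twist flows.

\begin{lemma}
\label{coset}
Let $A$ be a closed abelian subgroup of $G$, with Lie algebra $\fa$, and let $y\in G$. For almost every $z\in A$ such that $yz$ is regular, $\fa$ is orthogonal to $\fn(yz)$.
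\end{lemma}

\begin{proof}
Fix a maximal torus $T$. The map $(kT,t)\mapsto ktk^{-1}$ from $G/T\times T$ to $G$ is a local diffeomorphism wherever $t$ is regular. So the regular set is covered by countably many open sets $O$, each carrying smooth maps $k:O\to G$ and $\delta:O\to T$ such that $x=k(x)\delta(x)k(x)^{-1}$. Differentiating this identity gives
$$x^{-1}dx=(\Ad(x^{-1})-1)(dk\,k^{-1})+\Ad(k)(\delta^{-1}d\delta).$$
The first term is orthogonal to $\ft(x)$, and the second lies in $\ft(x)$. Let $\pr_x$ be the orthogonal projection onto $\ft(x)$. For $Y\in\fg$, we conclude that
\begin{equation}
\label{derivative}
\delta(x)^{-1}\frac{d}{ds}\Big|_{s=0}\delta(x\exp(sY))=\Ad(k(x))^{-1}\pr_x(Y).
\end{equation}

For each $O$ and each character $\chi$ of $T$, consider the smooth function $f(z)=\chi(\delta(yz))$ on the open set $\{z\in A\ |\ yz\in O\}$. The set where $f=1$ and $df\ne0$ is a hypersurface of $A$, so it is null. Let $z$ avoid these countably many null sets, and suppose that $x=yz$ lies in $O$. If $Y\in\fa$, then the vector in (\ref{derivative}) is annihilated by $d\chi$ for every $\chi$ such that $\chi(\delta(x))=1$. The common kernel of these characters is the closure of the group generated by $\delta(x)$. So the vector in (\ref{derivative}) lies in $\fa(\delta(x))$. Equivalently, $\pr_x(Y)\in\fa(x)$, which means that $Y$ is orthogonal to $\fn(x)$.
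\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
There are countably many crossing pairs, so we may fix one. Choose $m\ne0$ so that $\Gamma$ contains the class of the associated twist $\tau^m$. Let $F$ be the indicator function of the Borel set of $\rho$ for which $\rho(b)$ is regular and the orthogonality fails. We have $\rho^z(a)=\rho(a)$ and $\rho^z(b)=\rho(b)z$, and the Lie algebra of $A_m(\rho)$ is $\fa(\rho(a))$. So Lemma \ref{coset} shows that the inner integral in Lemma \ref{averaging} vanishes for every $\rho$. Hence $\int F\,d\tilde\nu=0$.
\end{proof}

\section{Rigidity for pairs of representations}
\label{sec:pairs}

In this section we prove Theorem \ref{pairs}. Throughout, $\rho_1$ and $\rho_2$ are generic and $\rho=(\rho_1,\rho_2)$ is balanced. If $a$ is non-separating, we write
$$\ft_i(a)=\ft(\rho_i(a)),\qquad\fa(a)=\fa(\rho(a)),\qquad\fn(a)=\fn(\rho(a)),$$
so that $\ft_1(a)\oplus\ft_2(a)=\fa(a)\oplus\fn(a)$. By (G1), the space $\fa(a)$ projects onto both $\ft_1(a)$ and $\ft_2(a)$. Consequently, a non-zero vector of $\fn(a)$ has two non-zero components.

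We first show that one relation, along one curve, produces a complete set of relations along every curve.

\begin{lemma}
\label{propagation}
If $\fn(b)\ne0$ for some non-separating $b$, then, for every non-separating $a$, both $\fa(a)$ and $\fn(a)$ are graphs of isomorphisms from $\ft_1(a)$ to $\ft_2(a)$.
\end{lemma}

\begin{proof}
Suppose first that $(a,b)$ is a crossing pair. Choose a non-zero rational vector $(h_1',h_2')$ in $\fn(b)$, so that $h_1'$ and $h_2'$ are both rational and non-zero. If $\fa(a)\cap\ft_1(a)\ne0$, then $\fa(a)$ contains a non-zero rational vector $(h,0)$. Since $\rho$ is balanced, $\langle h,h_1'\rangle=0$, which contradicts (G2). So $\fa(a)\cap\ft_1(a)=0$, and similarly $\fa(a)\cap\ft_2(a)=0$. As $\fa(a)$ projects onto both factors, it is the graph of an isomorphism. The same is then true of its orthogonal complement $\fn(a)$. In particular, $\fn(a)\ne0$.

Whether $\fn(b)$ vanishes depends only on the unoriented free homotopy class of $b$. Two simple closed curves which cross exactly once can be isotoped to a crossing pair. Moreover, any two non-separating simple closed curves are joined by a finite sequence of such curves in which consecutive terms cross exactly once \cite[Lem. 4.5]{FM}. So the first paragraph shows that $\fn(b')\ne0$ for every non-separating $b'$. Applying it once more, to a crossing pair $(a,b')$, proves the lemma.
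\end{proof}

\begin{proof}[Proof of Theorem \ref{pairs}]
Assume that $\fn(b)\ne0$ for some non-separating $b$. For $\phi\in\Aut^+(\pi)$, consider the following subspaces of $\fk_1\oplus\fk_2$:
$$\mathfrak A_\phi=\sum_{u\in U}\fa(\phi(u)),\qquad\mathfrak N_\phi=\sum_{v\in V}\fn(\phi(v)).$$
Each $(\phi(u),\phi(v))$ is a crossing pair, by Lemma \ref{families}, so $\mathfrak A_\phi$ is orthogonal to $\mathfrak N_\phi$. By Lemma \ref{propagation} and (G3), each of the two subspaces projects onto both $\fk_1$ and $\fk_2$. Hence
$$2\max(\dim\fk_1,\dim\fk_2)\le\dim\mathfrak A_\phi+\dim\mathfrak N_\phi\le\dim\fk_1+\dim\fk_2,$$
and equality holds throughout. It follows that $\mathfrak A_\phi$ is the graph of a linear isomorphism from $\fk_1$ to $\fk_2$, and that
\begin{equation}
\label{complement}
\mathfrak A_\phi=\mathfrak N_\phi^\perp.
\end{equation}

We claim that $\mathfrak A_\phi$ does not depend on $\phi$. If $\tau_i$ fixes $U$ pointwise, then $\mathfrak A_{\phi\tau_i}=\mathfrak A_\phi$ by definition. Otherwise $\tau_i$ fixes $V$ pointwise, by Lemma \ref{families}. Then $\mathfrak N_{\phi\tau_i}=\mathfrak N_\phi$, and (\ref{complement}) again gives $\mathfrak A_{\phi\tau_i}=\mathfrak A_\phi$. This holds for every $\phi$, and the $\tau_i$ generate $\Aut^+(\pi)$, so the claim follows. Let $\mathfrak A$ be the common value.

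If $\phi$ is conjugation by $\gamma\in\pi$, then $\mathfrak A_\phi=\Ad(\rho(\gamma))\,\mathfrak A_{\rm id}$. So $\mathfrak A$ is invariant under the closure $H$ of $\rho(\pi)$. On the other hand, $\mathfrak A$ is contained in the Lie algebra of $H$, because each $\fa(u)$ is. Therefore $[\mathfrak A,\mathfrak A]\subset\mathfrak A$, and $\mathfrak A$ is the graph of an isomorphism of Lie algebras $\theta:\fk_1\to\fk_2$. The invariance of $\mathfrak A$ says that
$$\theta\circ\Ad(\rho_1(\gamma))=\Ad(\rho_2(\gamma))\circ\theta$$
for every $\gamma\in\pi$. Thus $\rho_1$ and $\rho_2$ are isogenous.
\end{proof}

\section{Joining rigidity}
\label{sec:joinings}

We now prove Theorems \ref{independence} and \ref{joinings}. Let $\Gamma$ be twist-rich, let $(X_i,\mu_i)$ be a moduli space for the simple group $K_i$, and regard $X_1\times\cdots\times X_k$ as a subset of $\Hom(\pi,G)/G$, where $G=K_1\times\cdots\times K_k$.

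\subsection{Measures without relations}

\begin{lemma}
\label{no relations}
Let $\nu$ be a $\Gamma$-invariant probability measure on $X_1\times\cdots\times X_k$ whose marginals are absolutely continuous with respect to the $\mu_i$. If $\rho(a)$ is generating for $\tilde\nu$-almost every $\rho$ and every non-separating $a$, then $\nu=\mu_1\times\cdots\times\mu_k$.
\end{lemma}

\begin{proof}
Fix a crossing pair $(a,b)$, with twist $\tau$, and choose $m\ne0$ so that $\Gamma$ contains the class of $\tau^m$. For almost every $\rho$, the group $A_m(\rho)$ is the maximal torus of $G$ containing $\rho(a)$. In particular, it contains the element $e_i$ whose $i$th coordinate is $\rho_i(a)$ and whose other coordinates are trivial. Applying $\tau$ to the $i$th coordinate alone takes $\rho^z$ to $\rho^{ze_i}$. By Lemma \ref{averaging} and the invariance of Haar measure, this transformation preserves $\tilde\nu$.

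Twists about non-separating curves generate $\Mod(S)$, so $\nu$ is invariant under the action of $\Mod(S)$ on each coordinate separately. If $B\subset X_2\times\cdots\times X_k$ is a Borel set, the measure $\nu(\,\cdot\times B)$ on $X_1$ is thus $\Mod(S)$-invariant and absolutely continuous. By Theorem \ref{ergodic}, it equals $\nu(X_1\times B)\,\mu_1$. Repeating this argument for the remaining coordinates proves the lemma.
\end{proof}

When $k=1$, the hypothesis on $\rho(a)$ is automatic, by Proposition \ref{generic}. This gives the following.

\begin{corollary}
\label{twist-rich ergodic}
On any moduli space $(X,\mu)$, the only $\Gamma$-invariant probability measure which is absolutely continuous with respect to $\mu$ is $\mu$ itself. In particular, $\Gamma$ acts ergodically.
\end{corollary}

\subsection{Independence}

\begin{proof}[Proof of Theorem \ref{independence}]
By Propositions \ref{generic} and \ref{balanced}, $\tilde\nu$-almost every $\rho$ has generic coordinates and is balanced. By Lemma \ref{no relations}, it suffices to show that $\fn(\rho(b))=0$ almost everywhere, for each non-separating $b$. If $k=2$, this follows from Theorem \ref{pairs}.

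Let $k\ge3$ and assume, by induction, that any $k-1$ of the coordinates are independent under $\nu$, and hence under $\tilde\nu$. Fix a crossing pair $(a,b)$. By Lemma \ref{handles}, any $k-1$ of the pairs $(\rho_i(a),\rho_i(b))$ have an absolutely continuous joint law. So, almost surely, $\fa(\rho(a))$ projects onto the sum of any $k-1$ of the spaces $\ft(\rho_i(a))$, and the same holds for $b$.

Suppose that $\rho$ has these properties and that $\fn(\rho(b))\ne0$. Choose a non-zero rational vector $(h_1',\ldots,h_k')$ in $\fn(\rho(b))$. None of its components vanishes. Indeed, if $h_j'=0$, then the vector is orthogonal to the projection of $\fa(\rho(b))$ which forgets the $j$th coordinate, and so it is zero. Next, the projection of $\fa(\rho(a))$ which forgets the first coordinate is onto and is defined over $\mathbb Q$. So $\fa(\rho(a))$ contains a rational vector $(h_1,h_2,0,\ldots,0)$ with $h_2\ne0$. Since $\rho$ is balanced,
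$$\langle h_2,h_2'\rangle=-\langle h_1,h_1'\rangle.$$
The right hand side lies in a countable set which depends only on $(\rho_1(a),\rho_1(b))$. The pairs $(\rho_1(a),\rho_1(b))$ and $(\rho_2(a),\rho_2(b))$ have an absolutely continuous joint law, because $k\ge3$. By Lemma \ref{angles} and Fubini's theorem, such an equality occurs only on a null set.
\end{proof}

\subsection{Algebraic joinings}

\begin{proof}[Proof of Theorem \ref{joinings}]
The $K_i$ are now simply connected, so isomorphisms of their Lie algebras integrate to isomorphisms of groups. Two representations into the same group with the same adjoint representation differ by a homomorphism into the center. Hence two points are isogenous exactly when they correspond under a standard isomorphism.

Let $\Gamma'$ be the finite index subgroup of $\Gamma$ which acts trivially on each $H^1(S;Z(K_i))$. It is twist-rich and commutes with all the standard isomorphisms. Define the {\em type} of a point $(x_1,\ldots,x_k)$ to be the set of triples $(i,j,w)$ such that $w$ is a standard isomorphism with $w(x_i)=x_j$. There are finitely many types, and the points of a given type form a $\Gamma'$-invariant Borel set.

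Let $\nu$ be a $\Gamma$-joining, and let $\nu'$ be its normalized restriction to a type of positive measure. By Corollary \ref{twist-rich ergodic}, $\nu'$ is a $\Gamma'$-joining. The type divides the indices into blocks, according to isogeny. It expresses every coordinate in a block as the image of the first coordinate of that block under a fixed standard isomorphism. The first coordinates of the blocks are pairwise non-isogenous, so they are independent, by Theorem \ref{independence}. Thus $\nu'$ is algebraic, and $\nu$ is a convex combination of such measures.
\end{proof}

\noindent{\bf Remark:}
In genus 2, the hyperelliptic involution $\iota$ is central in $\Mod(S)$, so its graph carries a self-joining of $X(\ms{SU}(3))$. The map $\iota$ reverses the curve $a_1$ and preserves the oriented curve $[a_1,b_1]$. So $\rho\circ\iota$ can be conjugate to $\chi\cdot\rho$ only if $(\tr\rho(a_1))^3$ is real, and to $\chi\cdot\bar\rho$ only if $\tr\rho([a_1,b_1])$ is real. Both conditions define null sets, by Lemma \ref{handles}, whose proof is valid in genus 2. Hence this joining is singular with respect to every algebraic joining.

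\section{Isomorphisms, factors and orbit equivalence}
\label{sec:factors}

In this section, $K$ and $K'$ are simply connected simple groups and $\Gamma$ is twist-rich. As before, $\Gamma'$ is a finite index subgroup of $\Gamma$ which commutes with the standard isomorphisms. The algebraic joinings of two spaces are the product measure and the measures carried by graphs of standard isomorphisms.

\subsection{Isomorphisms}
We first check that $H^1(S;Z(K))\rtimes\Out(K)$ acts essentially freely on $X(K)$, so that it may be identified with $W(K)$.

\begin{lemma}
\label{free}
If $[\chi\cdot(\theta\circ\rho)]=[\rho]$ on a subset of $X(K)$ of positive measure, then $\chi$ is trivial and $\theta$ is inner.
\end{lemma}

\begin{proof}
Let $a$ be non-separating. By Lemma \ref{handles}, $\chi(a)\theta(x)$ is conjugate to $x$ for a set of $x\in K$ of positive Haar measure. The characters of $K$ are analytic and separate conjugacy classes, so this holds for every $x$. Taking $x=1$ gives $\chi(a)=1$, and so $\chi$ is trivial. Then $\theta$ fixes every irreducible character of $K$. Thus it acts trivially on the Dynkin diagram and is inner.
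\end{proof}

\begin{proof}[Proof of Theorem \ref{isomorphisms}]
Let $f:X(K)\to X(K')$ be measure preserving and $\Gamma$-equivariant. The image of $\mu$ on the graph of $f$ is a $\Gamma$-joining, and this graph is null for the product measure. By Theorem \ref{joinings}, for almost every $x$ there is a standard isomorphism $w$ with $f(x)=w(x)$. Each of the finitely many sets $\{f=w\}$ is $\Gamma'$-invariant, so one of them has full measure, by Corollary \ref{twist-rich ergodic}.

By Lemma \ref{free}, the element of $W(K)$ defined by $(\chi,\theta)$ commutes with $\Mod(S)$ exactly when $\chi$ is invariant under $\Mod(S)$. In that case $\chi(b)=\chi(ba)$ for every crossing pair $(a,b)$, so $\chi$ is trivial.
\end{proof}

\subsection{Factors}

\begin{proof}[Proof of Theorem \ref{factors}]
Let $p:X(K)\to(Y,\eta)$ be a factor map, and disintegrate $\mu=\int\mu_y\,d\eta(y)$. The measure
$$\nu=\int\mu_y\times\mu_y\,d\eta(y)$$
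is a $\Gamma$-joining carried by the set $\{(x,x')\ |\ p(x)=p(x')\}$. Write it as a convex combination of algebraic joinings. If $\mu\times\mu$ has a positive coefficient, then $\mu\times\mu$ is carried by this set. In that case $p$ is essentially constant, and the factor is trivial.

Otherwise, let $H$ be the subgroup of those $w\in W(K)$ such that $p\circ w=p$ almost everywhere. It is normalized by $\Gamma$, and $p$ descends to $X(K)/H$. Every graph which appears in $\nu$ with a positive coefficient is the graph of an element of $H$. So $\nu$-almost every pair lies in a single $H$-orbit, and hence almost every $\mu_y$ is carried by a single $H$-orbit. Therefore $X(K)/H\to Y$ is an isomorphism.
\end{proof}

The same construction applies to joinings with arbitrary actions.

\begin{proposition}
Let $\Gamma$ act on a standard probability space $(Y,\eta)$, preserving $\eta$, and let $\lambda$ be an ergodic joining of $X(K)$ and $Y$. Either $\lambda=\mu\times\eta$, or the conditional measures $\lambda_y$ of $\lambda$ over $Y$ are uniformly distributed on finite sets.
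\end{proposition}

\begin{proof}
Consider the $\Gamma$-joining $\nu=\int\lambda_y\times\lambda_y\,d\eta(y)$. If the isogenous pairs are $\nu$-null, then $\nu=\mu\times\mu$, by Theorem \ref{independence}. For every Borel set $B$, the function $\lambda_y(B)$ then has mean $\mu(B)$ and variance zero. So $\lambda=\mu\times\eta$.

Otherwise, since isogeny classes in $X(K)$ are finite, $\lambda_y$ has atoms for a set of $y$ of positive measure. The function $(x,y)\mapsto\lambda_y(\{x\})$ is $\Gamma$-invariant. By ergodicity, it is $\lambda$-almost everywhere equal to a positive constant.
\end{proof}

\subsection{Orbit equivalence}
We will use the following special case of a theorem of Kida.

\begin{theorem}{\rm (Kida \cite[Thm. 1.4]{kida})}
\label{kida}
Let $S$ be closed of genus at least 3. If two ergodic, essentially free, probability measure preserving actions of $\Mod(S)$ are stably orbit equivalent, then they are isomorphic after composing one of them with an automorphism of $\Mod(S)$.
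\end{theorem}

\begin{proof}[Proof of Theorem \ref{orbit}]
We first check that the action on $X(K)$ is essentially free. Suppose that the class of $\phi\in\Aut^+(\pi)$ fixes a set of positive measure. For each $\gamma\in\pi$, the regular function
$$\rho\mapsto\tr\Ad(\rho(\gamma))-\tr\Ad(\rho(\phi(\gamma)))$$
on $\Hom(\pi,K_{\mathbb C})$ vanishes on a set of positive $\tilde\mu$-measure. The variety $\Hom(\pi,K_{\mathbb C})$ is irreducible, by Li \cite{li}, and $\tilde\mu$ is in the Lebesgue class of a totally real submanifold of maximal dimension in its smooth locus. So the function vanishes identically.

Now lift the holonomy of a hyperbolic structure to $\ms{SL}_2(\mathbb R)$, and compose it with the principal homomorphism into $K_{\mathbb C}$. For this representation, $\tr\Ad(\rho(\gamma))$ is a strictly increasing function of the length of $\gamma$. So $\phi$ preserves the marked length spectrum of every hyperbolic structure, and acts trivially on Teichm\"uller space. Since $g\ge3$, its mapping class is trivial \cite[Section 12.1]{FM}.

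By Theorems \ref{ergodic} and \ref{kida}, a stable orbit equivalence yields an isomorphism $f:X(K)\to X(K')$ which is equivariant up to an automorphism of $\Mod(S)$. By Ivanov's theorem \cite{ivanov}, this automorphism is conjugation by an extended mapping class $\psi$. The map $\psi$ acts on $X(K')$ and preserves its volume, so $\psi^{-1}\circ f$ is measure preserving and equivariant. By Theorem \ref{isomorphisms}, it agrees almost everywhere with a standard isomorphism, and hence $K$ is isomorphic to $K'$.
\end{proof}

\end{document}
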